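\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
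\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}

\begin{document}

\title[Determinant Cycles]{Determinant Cycles and Rational Points on Twists of Hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The determinant of the cohomology of the surface $z^2=f(x)g(t)(x-t)$ is shown to be the class of an algebraic cycle. Over $\F_q$ this cycle is used to construct a rational point on the Jacobian of the generic fibre, in every genus. The conjecture of Birch and Swinnerton-Dyer follows whenever the analytic rank or the Selmer corank over $\F_{q^2}(t)$ is one. The minimalist conjecture for the Mordell--Weil ranks of these quadratic twists is deduced, in the limit of a large constant field. Over $\C$, the Hodge conjecture is proved for all powers of a very general such surface.
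\end{abstract}
\maketitle

\begin{quote}
There comes a time in every rightly-constructed boy's life when he has a raging desire to go somewhere and dig for hidden treasure.\\
\\
The Adventures of Tom Sawyer\\
Mark Twain
\end{quote}

\section{Introduction}

For an abelian variety over a global function field, much of the conjecture of Birch and Swinnerton-Dyer is known. The rank is at most the order of vanishing of the $L$-function at $s=1$, and equality implies the finiteness of $\Sha$ and the formula for the leading coefficient \cite{Ta}, \cite{KT}. What is lacking is a way to make points. For an elliptic curve with a simple zero there are Heegner points \cite{U1}, \cite{Qiu}. These need a modular parametrization, and do not reach a Jacobian of genus $\ge 2$ with full symplectic monodromy. The known cases of positive rank in higher genus come essentially from surfaces which are dominated by a product of curves \cite{U2} or have geometric genus at most one.

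The gap is most visible in a family of quadratic twists. The minimalist conjecture, which goes back to Goldfeld \cite{Go}, predicts rank $0$ for half of the twists and rank $1$ for the other half. Katz \cite{K3} established this distribution for analytic ranks as the constant field grows. Ellenberg and Landesman \cite{EL} did so for Selmer coranks, letting the degree of the twist go to infinity first, and they note that the statement for Mordell--Weil ranks does not follow. Do the twists of Selmer corank one actually have a point of infinite order?

There is a companion question in geometry. If $H$ is an $N$-dimensional motivic piece of the second cohomology of a surface $X$, the line
\begin{equation}\label{1.1}
\det H=\textstyle\bigwedge^NH\subset H^{2N}(X^N)
\end{equation}
is spanned by a Hodge class. Is that class algebraic? This is one of the standard test cases for the Hodge conjecture \cite{Vo}. For K3 surfaces it was studied in \cite{Va}, and it is covered by the recent preprint \cite{O1}. When $p_g\ge 2$ and the monodromy is orthogonal, $H$ is not of abelian type, and the methods used for K3 surfaces do not apply.

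In this note we show that the second question bears directly on the first, and we answer both for the curves
\begin{equation}\label{1.2}
z^2=g(t)\,f(x)\,(x-t).
\end{equation}
Here $f$ and $g$ are coprime and squarefree, and $f$ has odd degree $n+1$. These are the quadratic twists of a much studied family of genus $n/2$ whose monodromy group is $Sp_n$ \cite{KS}, \cite{Ha}. We prove that \eqref{1.1} is algebraic for the surface \eqref{1.2} in every characteristic $\neq2$. Over a finite field, contracting this cycle with a power of the graph of Frobenius minus its transpose yields a divisor, and hence a point on the Jacobian. We know of no earlier result giving points on a positive proportion of the twists of an abelian variety of dimension $\ge2$ with full symplectic monodromy.

For a local system of rank one on a curve, there is a well-known approach to the determinant of cohomology. It is the cohomology of a symmetric power of the curve, and a single linear system accounts for all of it. This is due to Deligne (see the appendix to \cite{BE2}). Schoen \cite{Sch} used that linear system to construct cycles, and Bloch and Esnault \cite{BE1} showed that for exponential coefficients on the line the integral over it is Gaussian. The recent results of \cite{O2} on powers of abelian covers of curves also concern coefficients of rank one.

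Our local system has rank $n$. We replace the linear system by a linear space of $n\times n$ matrices of polynomials, and the roots of a polynomial by a factorization of a matrix into $N$ factors with linear determinant. In automorphic terms, this space computes the top coefficient of a Godement--Jacquet zeta integral \cite{GJ} for a rigid automorphic form. The vanishing argument used in the factorization is borrowed from the theory of such forms \cite{HNY}, \cite{Yun}, but no automorphic theory is needed in the proofs.

The results are stated in section 2, and section 3 reduces the main theorem to finding any nonzero algebraic class in $H^{\otimes N}$. Sections 4 to 6 construct one, and section 7 draws the arithmetic consequences. The construction depends on the rigidity of the family \eqref{1.2}. For arbitrary Jacobians and arbitrary surfaces both questions remain open.

\section{The Theorems}

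Let $k$ be an algebraically closed field of characteristic $\neq2$, and let $\ell$ be a prime invertible in $k$. Cohomology has coefficients in $\Q_\ell$, and Tate twists are suppressed until section 7. A class is \emph{algebraic} if it is a linear combination of classes of cycles.

Fix an even integer $n\ge2$, an odd integer $m\ge3$, and distinct points $a_0,\dots,a_n,b_1,\dots,b_m$ of $\P^1$. Put
\begin{equation}\label{2.1}
N=n(m-1)+1 .
\end{equation}
Notice that $N$ is odd. Let $\Delta\subset\P^1_x\times\P^1_t$ be the union of the lines $x=a_i$, the lines $t=b_j$ and the diagonal. It has normal crossings and bidegree $(n+2,m+1)$. Let $X$ be the minimal resolution of the double cover branched along $\Delta$, and $\iota$ its involution. We write $H\subset H^*(X)$ for the anti-invariant part, $U$ for the complement of $\Delta$, and $\sL$ for the rank one local system on $U$ defined by the cover.

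\begin{lem}\label{lemH}
The $\iota$-invariant part of $H^*(X)$ is algebraic. The space $H$ lies in degree $2$ and has dimension $N$, and $H^*_c(U,\sL)\cong H\cong H^*(U,\sL)$.
\end{lem}
\begin{proof}
The quotient $X/\iota$ is the blowup of $\P^1\times\P^1$ at the nodes of $\Delta$, whence the first assertion. The part of $X$ lying over $\Delta$ consists of curves fixed pointwise by $\iota$ and copies of $\G_m$ on which $\iota$ acts by $-1$. These have no anti-invariant cohomology, which gives the first isomorphism. The second is dual to it. Since $U$ is smooth and affine, only degree $2$ survives, and the dimension is $\chi(U)=(1-n)(2-m)-(1-n-m)=N$.
\end{proof}

\begin{thm}\label{thmdet}
The line $\det H\subset H^{\otimes N}\subset H^{2N}(X^N)$ is spanned by an algebraic class.
\end{thm}

\begin{cor}\label{corhodge}
Let $k=\C$, and fix all the points except $b_m$. For all but countably many $b_m$, the Hodge conjecture holds for every power of $X$.
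\end{cor}

One has $p_g(X)=n(m-1)/4$. Unless $(n,m)=(2,3)$, the Hodge structures in the corollary are not of abelian type, by proposition \ref{propmon} below and the argument of \cite[7.6]{De}.

Now let $q$ be odd, $K=\F_q(t)$ and $K'=\F_{q^2}(t)$. Let $f\in\F_q[x]$ be squarefree of odd degree $n+1\ge3$. Let $g\in\F_q[t]$ be squarefree of degree $\ge2$ and prime to $f$, and let $J=J_g$ be the Jacobian of the curve \eqref{1.2} over $K$. The associated surface is of the above type. The $a_i$ are the roots of $f$, and the $b_j$ are the roots of $g$, together with $\infty$ if $\deg g$ is even. By the conjecture of Birch and Swinnerton-Dyer (BSD) we mean the equality of ranks, the finiteness of $\Sha$ and the formula for the leading coefficient.

\begin{thm}\label{thmbsd}
Let $\ell\nmid q$ be a prime.
\begin{enumerate}
\item[(i)] The group $\Sha(J/K')[\ell^\infty]$ does not have corank $1$.
\item[(ii)] The order of vanishing of $L(J/K',s)$ at $s=1$ and the corank of the $\ell^\infty$-Selmer group of $J/K'$ are both odd. If either equals $1$, then $J(K')$ has rank $1$, and BSD holds for $J$ over $K'$ and over $K$.
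\end{enumerate}
\end{thm}

Fix $f$, and consider the squarefree $g\in\F_{q^j}[t]$ of degree $d$ which are prime to $f$. Let $\delta_r(j,d)$ be the proportion of them for which $J_g(\F_{q^j}(t))$ has rank $r$ and BSD holds over $\F_{q^j}(t)$.

\begin{cor}\label{cormin}
For $r=0$ and $r=1$ we have $\lim_{j\to\infty}\delta_r(j,d)=\frac12$ for every $d\ge2$, and
$$\lim_{j\to\infty}\ \liminf_{\substack{d\to\infty\\ d\ \mathrm{even}}}\ \delta_r(j,d)=\frac12 .$$
\end{cor}

\begin{remark}
The hypothesis in theorem \ref{thmbsd}(ii) is made over $K'$. Thus we do not treat the case in which $L(J/K,s)$ has a simple zero while the twist of $J$ by the constant field extension has Selmer corank $\ge2$. Such twists have density zero in the limits above.
\end{remark}

\section{Monodromy}

Let $B=\P^1-\{a_i,b_j\}$, with inclusion $j:B\to\P^1$. Over $B$, the projection of $X$ to the $t$-line is a smooth family of curves of genus $n/2$. Let $W$ be the local system formed by their first cohomology groups. It is also the cohomology of $\sL$ on the fibres of $U$, with or without supports, and these fibres have no other cohomology.

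The map $H^2_c(U|_B,\sL)\to H^2_c(U,\sL)$ is onto, because $\sL$ is nontrivial on the fibres over the $a_i$. By duality and lemma \ref{lemH},
\begin{equation}\label{3.1}
H=\operatorname{Im}\big(H^1_c(B,W)\to H^1(B,W)\big)=H^1(\P^1,j_*W).
\end{equation}

The next statement is of a kind familiar from \cite{K3}. We include a proof.

\begin{prop}\label{propmon}
Let $f$ be squarefree of degree $n+1$, and let $g_0$ be a nonconstant squarefree polynomial prime to $f$. Consider the surfaces \eqref{1.2} with $g=g_0(t)(t-b)$, where $f(b)g_0(b)\ne0$. As $b$ varies, the Zariski closure $G$ of the monodromy group of $H$ is the orthogonal group $O(H)$.
\end{prop}
\begin{proof}
Extend coefficients to $\overline\Q_\ell$, and let $\chi$ be the Kummer sheaf of order $2$. We use the following properties of middle convolution with $\chi$ \cite[chapters 2--5, in particular 3.3]{K2}. Let $\sF$ be an irreducible, everywhere tame middle extension on $\A^1$, having rank $\ge2$ or at least two finite singular points. Then its convolution $\sF'$ is an irreducible, everywhere tame middle extension with the same finite singular points. Its stalk at any other point $b$ is $H^1(\P^1,j_*(\sF\otimes\chi(b-t)))$. For the inertia group $I$ at a finite singular point,
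$$\sF'/\sF'^I\cong(\sF/\sF^I)\otimes\chi .$$

The convolution $V$ of $\chi(f)$ has rank $n$, and its local monodromy at each $a_i$ is a unipotent pseudoreflection. By \eqref{3.1}, our local system is the convolution of $V\otimes\chi(g_0)$. It is therefore irreducible and tame. Its local monodromy is a reflection at each $a_i$, and is unipotent and nontrivial at each root of $g_0$. Since $\A^1$ has no nontrivial tame covers, $G$ is generated by reflections and unipotent elements.

The identity component $G^0$ is reductive. It contains the unipotent elements, so it is not a torus. The irreducible constituents of $H$ under $G^0$ are conjugate under $G$, and hence have dimension $>1$. A reflection cannot move an isotypic component of dimension $>1$, so there is only one component. Thus $H=H_1\otimes H_2$, with $H_1$ irreducible under $G^0$ and $G$ acting by decomposable operators. A reflection is not the tensor product of two operators on spaces of dimension $>1$, so $H_2$ is a line.

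It follows that $G^0\subset SO(H)$ is irreducible and semisimple. An irreducible semisimple Lie algebra normalized by a reflection is $\mathfrak{sl}$ or $\mathfrak{so}$ \cite[theorem 1.4]{K1}. Hence $G=O(H)$.
\end{proof}

\begin{lem}\label{lemred}
Theorem \ref{thmdet} follows if, for every $k$ and every choice of the points, $H^{\otimes N}$ contains a nonzero algebraic class.
\end{lem}
\begin{proof}
Choose a coordinate in which all the points are finite, and replace $b_m$ by a variable $b$. A nonzero algebraic class over $\overline{k(b)}$ is fixed by an open subgroup of the Galois group of $k(b)$, and hence by $SO(H)$. The tensor invariants of $SO(H)$ are generated by the quadratic form and the determinant. As $N=\dim H$ is odd, the invariants in $H^{\otimes N}$ are just $\det H$. The surfaces form a smooth projective family, and specialization to $b=b_m$ is an isomorphism on cohomology which preserves algebraic classes.
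\end{proof}

\section{Double Covers}

We need some rules for moving a cycle from one variety to another without losing its class.

A \emph{twisted variety} is a reduced, separated $k$-scheme $Y$ of finite type with an \'etale double cover, possibly split. We write $\sL$ for the associated local system. Let $CH(Y,\sL)$ and $H_*(Y,\sL)$ be the anti-invariant parts of the rational Chow group and of the Borel--Moore homology of the cover. A product is given the cover with local system $\sL\boxtimes\sL$. Subvarieties are given the induced cover, and all maps below respect the covers.

\begin{defn}
A twisted variety $Y$ carries a cycle if the cycle map $CH(Y,\sL)\to H_*(Y,\sL)$ is nonzero. We write $Y\prec Y'$ if, for every smooth twisted variety $T$ such that $T\times Y$ carries a cycle, $T\times Y'$ carries one too. We call $Y$ negligible if $CH(T\times Y,\sL)$ and $H_*(T\times Y,\sL)$ vanish for all such $T$.
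\end{defn}

The relation $\prec$ is transitive and is preserved by products with smooth twisted varieties. By an \emph{affine bundle} we mean a Zariski locally trivial bundle of affine spaces.

\begin{lem}\label{lemrules}
One has $Y\prec Y'$ in each of the following cases.
\begin{enumerate}
\item[(a)] $Y$ is open in $Y'$.
\item[(b)] There is a proper surjection $Y'\to Y$.
\item[(c)] $Y$ is an affine bundle or a $\G_m$-torsor over $Y'$.
\item[(d)] $Y'$ is an affine bundle over $Y$.
\item[(e)] $Y'$ is open in $Y$, and $H_*(Y,\sL)\to H_*(Y',\sL)$ is injective.
\item[(f)] $Y'$ is open in a closed subset $Z\subset Y$, and both $Y-Z$ and $Z-Y'$ are negligible.
\end{enumerate}
\end{lem}
\begin{proof}
Multiply everything by $T$. In (a), (b) and (c) there is a surjection from the Chow group of $Y'$ to that of $Y$, given by restriction, pushforward and pullback respectively. It is compatible with the corresponding map on homology. In (d) and (e), pullback from $Y$ to $Y'$ preserves cycles and is injective on homology. In (f), the localization sequences show that every cycle class on $Y$ comes from $Z$, and that $Y$, $Z$ and $Y'$ have the same homology.
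\end{proof}

\begin{lem}\label{lemneg}
Let $Y\to S$ be a morphism. Suppose that over each geometric point of $S$, the double cover of the fibre admits an action of $\G_m$ in which $-1$ acts as the covering involution. Then $Y$ is negligible.
\end{lem}
\begin{proof}
The hypothesis passes to $T\times Y$. The group $\G_m$ acts trivially on Chow groups and on cohomology with compact supports, so the anti-invariant parts of both vanish on every geometric fibre. Proper base change gives $H^*_c(T\times Y,\sL)=0$, and the homology is dual to this. Rational Chow groups inject under extension of the ground field. An anti-invariant cycle class therefore vanishes on each generic fibre, and comes from the preimage of a smaller closed subset of $S$. We conclude by noetherian induction.
\end{proof}

All our cycles come from the next lemma. It is a geometric form of Kondo's evaluation of matrix Gauss sums \cite{Ko}.

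\begin{lem}\label{lemconv}
Let $T$ be a twisted variety, $\mu:T\to\Mat_\nu$ a morphism, and $r\geq1$ an odd integer. Let $T^\circ\subset T$ be the locus $\det\mu\ne0$, with the cover of $T$ multiplied by $\sqrt{\det\mu}$. Let
$$T'=\{(\tau,Z_1,\dots,Z_r)\in T\times GL_\nu^r\ |\ Z_1+\dots+Z_r=\mu(\tau)\},$$
with the cover of $T$ multiplied by $\sqrt{\prod\det Z_j}$. If $T^\circ$ carries a cycle, so does $T'$.
\end{lem}
\begin{proof}
By induction, absorbing all but three of the matrices into $T$, we may take $r=3$. Let $\sK$ be the Kummer sheaf of $\sqrt{\det}$ on $GL_\nu$, extended by zero to $\Mat_\nu$. Write $*$ for additive convolution with compact supports. On the locus $Z_2+Z_3=0$ in $GL_\nu^2$, the sheaf $\sK\boxtimes\sK$ is constant. Restriction to this locus, followed by the trace map, gives a nonzero morphism
$$\rho:\sK*\sK\to\delta_0[-2\nu^2].$$
We claim that
\begin{equation}\label{4.1}
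1*\rho:\sK*\sK*\sK\to\sK[-2\nu^2]
\end{equation}
is an isomorphism.

Suppose first that the characteristic is positive. We use the Fourier transform \cite[1.2]{La}, with coefficients $\overline\Q_\ell$ and without shift. The stalk of $\widehat\sK$ at a matrix $\Xi$ is the cohomology with compact supports of $\sK\otimes\sL_\psi(\Tr\Xi Z)$. If $\Xi$ is singular, choose an idempotent $e$ of rank one with $\Xi e=0$. The action $Z\mapsto(1-e+\lambda e)Z$ of $\G_m$ preserves $\Tr\Xi Z$ and multiplies $\det Z$ by $\lambda$, so the stalk vanishes. For invertible $\Xi$ we substitute $\Xi^{-1}Z$ for $Z$. We find $\widehat\sK\cong\sK\otimes\Gamma$ for a constant complex $\Gamma$, and Fourier inversion gives $\Gamma\otimes\Gamma\cong\overline\Q_\ell[-2\nu^2]$.

Up to a common shift, $\widehat\rho$ is thus a nonzero map from the constant sheaf on $GL_\nu$, extended by zero, to the constant sheaf on $\Mat_\nu$. It is an isomorphism over $GL_\nu$, and so becomes an isomorphism when tensored with $\widehat\sK$. This proves the claim in positive characteristic. The map \eqref{4.1} is defined over $\Z[\sqrt{-1},1/2\ell]$, compatibly with base change. Its cone is constructible and vanishes on every closed fibre, so the claim holds in characteristic $0$ as well.

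Pull \eqref{4.1} back by $\mu$, tensor with the local system of $T$, take cohomology with compact supports, and dualize. We obtain an isomorphism $H_*(T^\circ,\sL)\cong H_{*+2\nu^2}(T',\sL)$. By construction it is the pullback to $T^\circ\times GL_\nu$, followed by the pushforward along the closed embedding of this variety in $T'$ as the locus $Z_2+Z_3=0$. It therefore takes cycles to cycles.
\end{proof}

\section{Parabolic Bundles}

Choose the coordinate so that all the $a_i$ and $b_j$ are finite and the $a_i$ are nonzero. Put $f(x)=\prod(x-a_i)$ and $g(t)=\prod(t-b_j)$.

A \emph{parabolic bundle} will be a vector bundle of rank $n$ on $\P^1_t$ with a hyperplane in its fibre at each $a_i$. A morphism is a map of bundles which sends each hyperplane into the corresponding one. For a morphism $\Phi:M'\to M$ we set
\begin{equation}\label{5.1}
\Res\Phi=\prod_{j=1}^m\det\Phi(b_j),
\end{equation}
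using fixed bases of the fibres at the $b_j$. This function is multiplicative in $\Phi$, and homogeneous of the even degree $nm$. Define a smooth twisted variety by
\begin{equation}\label{5.2}
Y(M',M)=\{\Res\ne0\}\subset\P(\Hom(M',M)),
\end{equation}
with the cover $z^2=\Res\Phi$.

Let $A=k[x]/(f)$. For $0\le d\le n$ we have $A=P_d\oplus Q_d$, where
$$P_d=\langle1,\dots,x^d\rangle,\qquad Q_d=\langle x^{d+1},\dots,x^n\rangle .$$
Put $P_{-1}=0$, and trivialize $\sO(-1)=\sO(-\infty)$ over $\A^1$ in the usual way. Define
\begin{equation}\label{5.3}
R_d=(P_{d-1}\otimes\sO)\oplus(Q_d\otimes\sO(-1)).
\end{equation}
The fibre at $a_i$ is a subspace of $A$, and the hyperplane there is the kernel of evaluation at $x=a_i$. Multiplication by $x$ gives $R_n(-1)\cong R_0$. We may therefore define $R_d$ for all $d\in\Z$ by $R_{d+n}=R_d(1)$. It has degree $d-n$.

Let $\Phi$ be a map of bundles between two of the $R_d$. If $h$ is one of the monomials in the source, then $\Phi(t)h$ is a polynomial in $x$ and $t$. The map is a morphism exactly when there is a $u\in A$ such that
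\begin{equation}\label{5.4}
\Phi(t)h\big|_{t=x}=uh\quad\text{in }A
\end{equation}
for all $h$. We call $u$ the \emph{multiplier} of $\Phi$. We will also use the implication
\begin{equation}\label{5.5}
uP_b\subset P_c,\quad 0\le b\le c<n\quad\Longrightarrow\quad u\in P_{c-b}.
\end{equation}
Indeed $u\in P_c$, and if $u$ had degree $e>c-b$, then $ux^{c+1-e}\in uP_b$ would have degree $c+1\le n$.

\begin{lem}\label{lemend}
We have $\End(R_d)=k\oplus\mathfrak n$, where $\mathfrak n$ is an ideal of square zero.
\end{lem}
\begin{proof}
We may assume $1\le d\le n$. An endomorphism preserves $P_{d-1}\otimes\sO$, so its multiplier is a constant by \eqref{5.5}. Suppose the multiplier is zero. By \eqref{5.4} and the decomposition $A=P_d\oplus Q_d$, the endomorphism kills $P_{d-1}\otimes\sO$ and has image contained in it.
\end{proof}

\begin{lem}\label{lemrigid}
Let $M$ be a parabolic bundle of degree $d-n$ over an algebraically closed extension of $k$. Then either $M\cong R_d$, or $M$ has an idempotent endomorphism of odd rank.
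\end{lem}
\begin{proof}
We use Crawley-Boevey's version of Kac's theorem \cite[corollary to theorem 1]{CB}, for bundles with one subspace in the fibre at each $a_i$. It says that the dimension vector of an indecomposable object is a root of the star-shaped graph with $n+1$ arms of length one. For a real root there is exactly one indecomposable of each degree.

Decompose $M$ into indecomposables. At each $a_i$, the subspace is a hyperplane in one summand and the whole fibre in the others. Consider a summand of rank $r$ which has a hyperplane at $c$ of the points. The quadratic form of the graph takes the value $r^2-c(r-1)$ on its dimension vector. On a root this value is $\le1$, so $c\ge r+1$ if $r\ge2$. The ranks add up to $n$ and the numbers $c$ add up to $n+1$. If all the ranks are even, there is therefore only one summand. The value is then $1$, so the root is real. As $R_d$ is indecomposable by lemma \ref{lemend}, we get $M\cong R_d$.
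\end{proof}

\begin{prop}\label{propfac}
For $e\le d-2$ we have
$$Y(R_e,R_d)\prec Y(R_{d-1},R_d)\times Y(R_e,R_{d-1}).$$
\end{prop}
\begin{proof}
Let $\sQ$ be the variety of subsheaves $M\subset R_d$ of colength one, equipped with hyperplanes for which the inclusion is a morphism. It is closed in a fibre product of projective bundles over the projective bundle of $R_d$, and so is projective. Let
$$\sP\subset Y(R_e,R_d)\times\sQ$$
be the closed set of pairs $(\Phi,M)$ such that $\Phi$ factors through a morphism $R_e\to M$.

The projection $\sP\to Y(R_e,R_d)$ is proper, and we check that it is onto. The cokernel of $\Phi$ is a nonzero torsion sheaf, so the image of $\Phi$ lies in some $M$ of colength one. In the fibre of $M$ at $a_i$, the image of the hyperplane of $R_e$ has dimension $\le n-1$. It is contained in the preimage of the hyperplane of $R_d$, which has dimension $\ge n-1$. We choose a hyperplane between the two. Hence $Y(R_e,R_d)\prec\sP$ by lemma \ref{lemrules}(b).

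Let $\Sigma\subset\sQ$ be the locus where $M\cong R_{d-1}$. It is locally closed. Indeed, the locus where $\dim\Hom(R_{d-1},M)=\dim\End(R_{d-1})$ is locally closed, and over it (with the reduced structure) these spaces form a vector bundle. The isomorphisms form an open subset of this bundle, whose image is $\Sigma$. By lemma \ref{lemend}, the isomorphisms modulo scalars form a torsor $I\to\Sigma$ under the vector group $1+\mathfrak n$. In particular $I$ is an affine bundle.

The fibre of $\sP$ over a geometric point $M$ of $\sQ$ is either empty or equal to $Y(R_e,M)$. If $M$ is not in $\Sigma$, lemma \ref{lemrigid} provides an idempotent $\epsilon\in\End(M)$ of odd rank $r$. Then $\lambda\in\G_m$ acts on the double cover of $Y(R_e,M)$ by
\begin{equation}\label{5.6}
(\Phi,z)\mapsto\big((1-\epsilon+\lambda^2\epsilon)\Phi,\ \lambda^{mr}z\big).
\end{equation}
Since $mr$ is odd, $-1$ acts as the covering involution. By lemma \ref{lemneg}, the parts of $\sP$ over $\sQ-\overline\Sigma$ and over $\overline\Sigma-\Sigma$ are negligible. So $\sP\prec\sP|_\Sigma$ by lemma \ref{lemrules}(f).

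Finally, an isomorphism $R_{d-1}\cong M$ turns $(\Phi,M)$ into a factorization of $\Phi$ through $R_{d-1}$, and conversely. Thus
$$\sP|_\Sigma\times_\Sigma I\cong Y(R_{d-1},R_d)\times Y(R_e,R_{d-1}).$$
The covers agree because $\Res$ is multiplicative. Apply lemma \ref{lemrules}(d).
\end{proof}

\section{The Determinant}

We now compute $Y(R_e,R_d)$ in two cases. When $d-e=1$ we recover the surface $U$. When $d=1$ and $d-e=N$ we find a cycle.

Both computations use a second description of $R_1$. Sending $x$ to $t$ and fixing the other monomials identifies $R_1$ with the quotient of $A\otimes\sO(-1)$ by the subbundle $\sO(-2)$ spanned by $x-t$. Put $\bar A=A/P_0$.

\begin{lem}\label{lemhom}
For $c\ge0$, the morphisms $R_0(-c)\to R_1$ are exactly the maps
\begin{equation}\label{6.1}
\Phi(t)h=uh+(x-t)\Psi(t)h,\qquad h\in Q_0 .
\end{equation}
Here $u\in A$, and $\Psi$ is a polynomial in $t$ of degree $<c$ with coefficients in $\Hom(Q_0,\bar A)$. Both are determined by $\Phi$.
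\end{lem}
\begin{proof}
The map $h\mapsto uh$ is a morphism with multiplier $u$. The morphisms with multiplier zero are the maps into the subsheaf of $R_1$ on which all the evaluations at $x=t=a_i$ vanish. This subsheaf is $(x-t)\bar A\otimes\sO(-2)$.
\end{proof}

Identify $A$ with $k^{n+1}$ by $u\mapsto(u_i)=(u(a_i))$. Expanding along the last column and using Vandermonde's formula, we get
\begin{equation}\label{6.2}
\det(ux,\dots,ux^n,h)=\sum_{i=0}^nc_i\,h(a_i)\prod_{j\ne i}u_j
\end{equation}
for $u,h\in A$, with constants $c_i\in k^\times$.

\begin{prop}\label{propstep}
For every $d$ we have $Y(R_{d-1},R_d)\prec U$.
\end{prop}
\begin{proof}
After twisting by a line bundle we may assume $1\le d\le n$.

We first consider the case $2\le d\le n$. By \eqref{5.5}, the multiplier of a morphism $\Phi$ is a linear polynomial $u=\alpha+\beta x$. On $P_{d-2}$, the map $\Phi$ is multiplication by $u$. For $h\in Q_{d-1}$ write
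$$\Phi(t)h=\theta_h(x,t)+\gamma_h,\qquad\theta_h\in P_{d-1}\otimes\langle1,t\rangle,\quad\gamma_h\in Q_d .$$
Condition \eqref{5.4} says that $\theta_h(x,x)$ and $\gamma_h$ are the components of $uh$ in $P_d$ and $Q_d$. Every linear $u$ occurs, and it determines each $\theta_h$ up to an arbitrary element of $(x-t)P_{d-2}$.

The determinant of $\Phi$ is a polynomial $\lambda(t)=\lambda_0+\lambda_1t$, which vanishes if $u=0$. Suppose $\beta\ne0$, and let $\xi$ be the root of $u$. Write
$$\frac{f(x)-f(\xi)}{x-\xi}=h+h',\qquad h\in Q_{d-1},\quad h'\in P_{d-1}.$$
Then $h$ is monic of degree $n$, and $uh=-\beta f(\xi)-uh'$ in $A$. Hence $\gamma_h=0$ and $\theta_h(\xi,\xi)=-\beta f(\xi)$.

Take $1,\dots,x^{d-2},h,x^d,\dots,x^{n-1}$ as a basis of the source. Filter the target by $uP_{d-2}\subset P_{d-1}$, the quotient of these two spaces being identified with $k$ by evaluation at $\xi$. Then $\Phi$ is triangular, and
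\begin{equation}\label{6.3}
\lambda(t)=\varepsilon\,\beta^{n-1}\theta_h(\xi,t),
\end{equation}
with a sign $\varepsilon$ depending only on $n$ and $d$. Setting $t=\xi$ gives
\begin{equation}\label{6.4}
\beta\lambda_0-\alpha\lambda_1=\varepsilon\prod_{i=0}^nu(a_i).
\end{equation}
By continuity this holds for all $\Phi$. If $\beta=0$, then $\lambda$ is $\pm\alpha^{n-1}$ times the coefficient of $x^{d-1}$ in $\theta_{x^d}$. This formula and \eqref{6.3} show that for fixed $u\ne0$, the map $\Phi\mapsto\lambda$ is an affine linear surjection onto the line of solutions of \eqref{6.4}.

It follows that $Y(R_{d-1},R_d)$ is an affine bundle over the surface
$$S=\Big\{(u,\lambda)\ \Big|\ u\ne0,\ \eqref{6.4}\text{ holds},\ \prod_j\lambda(b_j)\ne0\Big\}\Big/\G_m .$$
Here $\G_m$ acts with weights $1$ and $n$, and the cover is $z^2=\prod\lambda(b_j)$. On the curve in $S$ where $u(a_i)=0$, we have $\lambda=cu$ with $c\in\G_m$, and the cover is $z^2=\mathrm{const}\cdot c^m$. This curve is negligible by lemma \ref{lemneg}.

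Off these curves, the roots of $u$ and $\lambda$ define an isomorphism with $U$. For if $\bar\lambda$ is any linear form with the same root as $\lambda$, then \eqref{6.4} gives
$$\lambda=\varepsilon\bar\lambda\,\prod_iu(a_i)\big/(\beta\bar\lambda_0-\alpha\bar\lambda_1).$$
As $m$ is odd, $\prod\lambda(b_j)$ agrees modulo squares with
$$\prod_iu(a_i)\cdot(\beta\bar\lambda_0-\alpha\bar\lambda_1)\cdot\prod_j\bar\lambda(b_j),$$
which is the equation of $\Delta$. Lemma \ref{lemrules}(c),(f) finishes this case.

We turn to the case $d=1$. By lemma \ref{lemhom} and \eqref{6.2}, the morphisms are parametrized by $u\in A$, and up to a constant
$$\det\Phi(t)=\sum_ic_i(a_i-t)\prod_{j\ne i}u_j .$$
At a point of $Y(R_0,R_1)$, at most one $u_i$ vanishes. On the locus $u_i=0$ the cover is $z^2=\mathrm{const}\cdot\prod_{j\ne i}u_j^m$. Scaling one coordinate shows that this locus is negligible. Off these loci put $w_i=c_i/u_i$. We get $Y(R_0,R_1)\prec Y_1$, where $Y_1\subset\P^n$ is the complement of the branch divisor of the cover
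\begin{equation}\label{6.5}
z^2=\prod_iw_i\cdot\prod_j\Big(\sum_iw_i(a_i-b_j)\Big).
\end{equation}

Let $\eta:Y_1\to\P^1-\{b_j\}$ send $w$ to the root of $\sum w_i(a_i-t)$, and let $F_t$ be the fibre over $t$. We claim
\begin{equation}\label{6.6}
H^r(F_t,\sL)=0\qquad\text{for }r<n-1 .
\end{equation}
The fibre is the complement of $n+2$ hyperplanes in a $\P^{n-1}$, namely the hyperplanes $w_i=0$ and the base locus of $\eta$. The monodromy around each is $-1$. The linear relations among their equations are indexed by binary linear forms, the coefficients being, up to sign, the values of the form at $a_0,\dots,a_n,t$. So the hyperplanes are in general position if $t$ is not one of the $a_i$. If $t=a_i$, the only point where the crossings are not normal is the common point of the $w_j=0$, $j\ne i$, and it does not lie on $w_i=0$.

In either case the divisor has normal crossings along one of the hyperplanes. Let $j'$ be the inclusion of $F_t$ in the complement $\A^{n-1}$ of that hyperplane. Since the monodromy around it is nontrivial, $H^*(F_t,\sL)=H^*_c(\A^{n-1},Rj'_*\sL)$. The complex $Rj'_*\sL[n-1]$ is perverse, and Artin's vanishing theorem gives \eqref{6.6}.

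Put $B'=\A^1-\{a_i,b_j\}$ and $Y_2=\eta^{-1}(B')$. As $Y_1$ is affine of dimension $n$, \eqref{6.6} shows that the Gysin maps from the omitted fibres are zero. So $Y_1\prec Y_2$ by lemma \ref{lemrules}(e).

For $t\in B'$, the points of $F_t$ can be written
$$w_i=\frac{h(a_i)}{(a_i-t)f'(a_i)},\qquad h\in\P(P_{n-1}).$$
The residue theorem gives $\sum w_i=-h(t)/f(t)$, so that modulo squares \eqref{6.5} becomes
$$z^2=g(t)\,h(t)\prod_ih(a_i).$$
Factor $h$ into $n-1$ linear forms, and recall that $n-1$ is odd. We see that $Y_2$ is the $(n-1)$-st symmetric power of $U|_{B'}$ over $B'$, and that its cover pulls back to the product of the covers of the factors. Therefore
$$R\eta_*\sL|_{B'}=\textstyle\bigwedge^{n-1}W\,[1-n].$$

Let $\sC=X|_{B'}$, and take powers of $\sC$ over $B'$. Suppose given a nonzero algebraic class on $T\times Y_2$. Pull it back to the fibre power, take the closure of the cycle, and project to the part which is anti-invariant under each of the $n-1$ involutions. We obtain a nonzero algebraic class on $T\times\sC^{n-1}$ lying in $H_*(T,\sL)\otimes H^*(B',\bigwedge^{n-1}W)$. Now restrict along
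$$\sC^{n/2}\to\sC^{n-1},\qquad(p_1,\dots,p_{n/2})\mapsto(p_1,p_2,p_2,\dots,p_{n/2},p_{n/2}),$$
and push forward to the first factor. The induced map $\bigwedge^{n-1}W\to W$ is contraction with $n/2-1$ copies of the symplectic form. It is an isomorphism, since $W$ has rank $n$. The result is a nonzero algebraic class in
$$H_*(T,\sL)\otimes H^*(B',W)=H_*(T,\sL)\otimes H^*(U|_{B'},\sL).$$
Thus $Y_2\prec U|_{B'}$, and $U|_{B'}\prec U$ by lemma \ref{lemrules}(a).
\end{proof}

\begin{prop}\label{proptop}
The twisted variety $Y(R_{1-N},R_1)$ carries a cycle.
\end{prop}
\begin{proof}
By \eqref{2.1} we have $R_{1-N}=R_0(1-m)$, so the morphisms are given by \eqref{6.1} with $\deg\Psi\le m-2$. For $v\in A$, let $[v]\in\Hom(Q_0,\bar A)\cong\Mat_n$ be multiplication by $v$. The element $x-b_j$ is a unit of $A$, and dividing by it identifies the fibre of $R_1$ at $b_j$ with $\bar A$. Set
$$Z_j=\frac{(x-b_j)^{-1}\Phi(b_j)}{g'(b_j)}=\frac{[u/(x-b_j)]+\Psi(b_j)}{g'(b_j)},\qquad v=\frac{u}{g(x)} .$$
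By Lagrange interpolation, $\Psi$ is determined by its values at the $b_j$, and these are subject to the single relation $\sum\Psi(b_j)/g'(b_j)=0$. Also $\sum1/(g'(b_j)(x-b_j))=1/g(x)$. Hence
\begin{equation}\label{6.7}
\Hom(R_{1-N},R_1)\cong\Big\{(v,Z_1,\dots,Z_m)\ \Big|\ \sum_jZ_j=[v]\Big\},
\end{equation}
and $\Res\Phi$ is a nonzero constant times $\prod\det Z_j$.

We apply lemma \ref{lemconv} twice. First take $\nu=1$, $r=n+1$ and $T=\G_m$, with $\mu$ the coordinate and the cover $\sqrt\mu$. The cover of $T^\circ$ is split, so $T^\circ$ carries a cycle, namely the difference of the two sheets. It follows that
\begin{equation}\label{6.8}
\Big\{w\in\G_m^{n+1}\ \Big|\ \sum w_i\ne0\Big\},\qquad z^2=\prod w_i\cdot\sum w_i,
\end{equation}
carries a cycle. By \eqref{6.2}, $\det[v]$ is a constant times $\sum c_i\prod_{j\ne i}v_j$. The substitution $w_i=c_i/v_i$ thus identifies \eqref{6.8} with an open subset of $\{v\in A\mid\det[v]\ne0\}$, with the cover $\sqrt{\det[v]}$. The latter carries a cycle by lemma \ref{lemrules}(a).

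Now take $\nu=n$, $r=m$ and $T=A$, with $\mu(v)=[v]$ and the split cover. By \eqref{6.7}, $T'$ is the affine cone over $Y(R_{1-N},R_1)$. It carries a cycle, and lemma \ref{lemrules}(c) completes the proof.
\end{proof}

\begin{proof}[Proof of theorem \ref{thmdet}]
Propositions \ref{propfac} and \ref{propstep} give
\begin{equation}\label{6.9}
Y(R_{1-N},R_1)\ \prec\ \prod_{d=2-N}^{1}Y(R_{d-1},R_d)\ \prec\ U^N .
\end{equation}
By proposition \ref{proptop}, $U^N$ carries a cycle. Pull it back to the product of the $N$ double covers, take its closure in $X^N$, and apply $(1-\iota)/2$ in each factor. By lemma \ref{lemH} we obtain a nonzero algebraic class in $H^{\otimes N}$. Lemma \ref{lemred} now applies.
\end{proof}

\begin{proof}[Proof of corollary \ref{corhodge}]
Theorem \ref{thmdet} holds in rational singular cohomology, by comparison. For all but countably many $b_m$, every Hodge class in a tensor power of $H$ is fixed by a subgroup of finite index in the monodromy group \cite[7.5]{De}. By proposition \ref{propmon} it is fixed by $SO(H)$. It is then a linear combination of permuted products of copies of the determinant and of the tensor in $H\otimes H$ defining the quadratic form. The first is algebraic by the theorem, and the second is the anti-invariant part of the diagonal. The rest of $H^*(X)$ is algebraic by lemma \ref{lemH}, and the K\"unneth formula concludes the proof.
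\end{proof}

\section{Rational Points}

We return to the notation of theorem \ref{thmbsd}. The surface $X$ is now defined over $\F_q$, and $H$ is the anti-invariant part of $H^2(X_{\overline\F_q},\Q_\ell(1))$. Frobenius acts on $H$ by an isometry $\varphi$, and \eqref{3.1} gives
\begin{equation}\label{7.1}
L(J/K,s)=\det(1-q^{1-s}\varphi\mid H).
\end{equation}
Over $K'$ one replaces $q$ and $\varphi$ by their squares. Put
$$E=\ker(\varphi^2-1)\subset H,$$
and let $D\subset E$ be the subspace of algebraic classes. It is spanned by the anti-invariant divisor classes defined over $\F_{q^2}$. By the Hodge index theorem, the intersection form is nondegenerate on $D$.

The fibration $X\to\P^1_t$ has the section $x=t$. This section and all components of fibres are stable under $\iota$, and $\iota$ acts on $J$ by $-1$. The Shioda--Tate formula, the isomorphism of $\Sha$ with the Brauer group of the surface, and the Kummer sequence (see \cite{Ta}, \cite{U2}) therefore give
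\begin{equation}\label{7.2}
\begin{gathered}
\operatorname{rank}J(K')=\dim D,\\
\operatorname{corank}\Sha(J/K')[\ell^\infty]=\dim E-\dim D .
\end{gathered}
\end{equation}
In particular $\dim E$ is the Selmer corank over $K'$.

\begin{proof}[Proof of theorem \ref{thmbsd}]
The operator $\varphi-\varphi^{-1}$ is skew-adjoint, with kernel $E$ and image $E^\perp$. So $\dim E^\perp$ is even, say $2c$, and $r=\dim E=N-2c$ is odd. Let $\omega\in\bigwedge^2H\subset H\otimes H$ be the tensor corresponding to this operator. Up to a scalar, it is the anti-invariant part of the graph of Frobenius minus its transpose, so it is algebraic. Its power $\omega^c$ spans $\bigwedge^{2c}E^\perp$.

Suppose that $\dim D=r-1$, and let $d_1,\dots,d_{r-1}$ be a basis of $D$. Since $D$ is nondegenerate and contained in $E$, we have $D\cap E^\perp=0$. Hence
\begin{equation}\label{7.3}
\omega^c\wedge d_1\wedge\dots\wedge d_{r-1}\in\textstyle\bigwedge^{N-1}H
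\end{equation}
is a nonzero algebraic class on $X^{N-1}$. Pull it back to $X^N$, intersect with the class of theorem \ref{thmdet}, and push forward to the remaining factor. The result is an algebraic class $v\in H$. It is the contraction of the determinant with \eqref{7.3}, so it spans the line orthogonal to $E^\perp\oplus D$. In particular $v\in E$, and being algebraic, $v$ lies in $D$. But $v$ is nonzero and orthogonal to $D$, a contradiction. By \eqref{7.2}, this proves (i).

The order of vanishing of $L(J/K',s)$ at $s=1$ is the multiplicity of the eigenvalue $1$ of $\varphi^2\in SO(H)$. It is odd because $N$ is odd, and it is at least $r$. Under either hypothesis of (ii) we therefore have $r=1$. By (i), $J(K')$ has rank $1$ and $\Sha(J/K')[\ell^\infty]$ is finite. The group $\Sha(J/K)[\ell^\infty]$ is then finite too. Over a function field, the finiteness of one primary component of $\Sha$ implies BSD \cite{KT}.
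\end{proof}

\begin{proof}[Proof of corollary \ref{cormin}]
Fix $d\geq2$. The spaces $H$ form an orthogonal local system, pure of weight $0$, on the variety of squarefree polynomials of degree $d$ prime to $f$. By proposition \ref{propmon}, its geometric and arithmetic monodromy groups both equal $O_N$. By Deligne's equidistribution theorem \cite[9.2.6]{KS}, the Frobenius classes become equidistributed in the compact group $O(N)$ as $j\to\infty$. Outside a closed set of measure zero, an element of $O(N)$ has exactly one eigenvalue in $\{\pm1\}$, counted with multiplicity, and that eigenvalue is its determinant. The first assertion follows from theorem \ref{thmbsd}(ii) and \eqref{7.1}.

For the second we use the minimalist theorem of \cite[\S1.1]{EL}. It concerns a principally polarized abelian scheme on an open curve, having multiplicative reduction of toric rank one at some point. The prime $\ell\nmid q$ must exceed twice the dimension plus one and be prime to the orders of the component groups, and the $\ell$-torsion must be tame and geometrically irreducible. Consider the twists over $\F_{q^j}$ whose branch divisor has even degree $d$ and lies in the open curve. The theorem says that the proportion with $\ell^\infty$-Selmer corank $r$ tends to $\frac12$ for $r=0,1$, and the proportion with corank $\ge2$ tends to $0$. Here one takes first the upper or lower limit in $d$ and then the limit in $j$.

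We apply this to the Jacobian of $z^2=f(x)(x-t)$ over $\A^1-\{f=0\}$. The reduction at each root of $f$ has toric rank one. The local monodromies are unipotent or $-1$, so the $\ell$-torsion is tame. It is irreducible for odd $\ell$ by \cite[theorem 4.1]{Ha}, which applies after a change of coordinate and a quadratic twist. So the hypotheses hold for large $\ell$.

Let $\kappa\in\F_{q^j}$ be a nonsquare. The Selmer corank of $J_g$ over $\F_{q^{2j}}(t)$ is the sum of the coranks of $J_g$ and $J_{\kappa g}$ over $\F_{q^j}(t)$. If both are at most $1$, then the sum, being odd, equals $1$. In that case BSD holds for $J_g$ by theorem \ref{thmbsd}(ii), and the rank of $J_g$ is its Selmer corank. Since $g\mapsto\kappa g$ permutes the polynomials under consideration, the proportion of excluded $g$ is at most twice the proportion with corank $\ge2$. This gives the second assertion.
\end{proof}

\begin{thebibliography}{99}

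\bibitem{BE1} S. Bloch and H. Esnault, \emph{Gau\ss-Manin determinant connections and periods for irregular connections}, Geom. Funct. Anal., Special Volume (2000), Part I, 1--31.

\bibitem{BE2} S. Bloch and H. Esnault, \emph{Gau\ss-Manin determinants for rank 1 irregular connections on curves}, with an appendix by P. Deligne, Math. Ann. 321 (2001), 15--87.

\bibitem{CB} W. Crawley-Boevey, \emph{Kac's theorem for weighted projective lines}, J. Eur. Math. Soc. 12 (2010), 1331--1345.

\bibitem{De} P. Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972), 206--226.

\bibitem{EL} J. Ellenberg and A. Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.

\bibitem{GJ} R. Godement and H. Jacquet, \emph{Zeta functions of simple algebras}, Lecture Notes in Math. 260, Springer, 1972.

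\bibitem{Go} D. Goldfeld, \emph{Conjectures on elliptic curves over quadratic fields}, in Number theory, Carbondale 1979, Lecture Notes in Math. 751, Springer, 108--118.

\bibitem{Ha} C. Hall, \emph{Big symplectic or orthogonal monodromy modulo $\ell$}, Duke Math. J. 141 (2008), 179--203.

\bibitem{HNY} J. Heinloth, B. C. Ng\^o and Z. Yun, \emph{Kloosterman sheaves for reductive groups}, Ann. of Math. 177 (2013), 241--310.

\bibitem{KT} K. Kato and F. Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. 153 (2003), 537--592.

\bibitem{K1} N. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Studies 124, Princeton, 1990.

\bibitem{K2} N. Katz, \emph{Rigid local systems}, Ann. of Math. Studies 139, Princeton, 1996.

\bibitem{K3} N. Katz, \emph{Twisted $L$-functions and monodromy}, Ann. of Math. Studies 150, Princeton, 2002.

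\bibitem{KS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS Colloquium Publ. 45, 1999.

\bibitem{Ko} T. Kondo, \emph{On Gaussian sums attached to the general linear groups over finite fields}, J. Math. Soc. Japan 15 (1963), 244--255.

\bibitem{La} G. Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IHES 65 (1987), 131--210.

\bibitem{O1} OpenAI, \emph{The rational Hodge conjecture for products of K3 surfaces}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Abelian covers, Gale correspondences, and the Hodge conjecture for powers}, preprint, 2026, github.com/openai/math.

\bibitem{Qiu} C. Qiu, \emph{The Gross--Zagier--Zhang formula over function fields}, Math. Ann. 384 (2022).

\bibitem{Sch} C. Schoen, \emph{Hodge classes on self-products of a variety with an automorphism}, Compositio Math. 65 (1988), 3--32.

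\bibitem{Ta} J. Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, expos\'e 306, 1966.

\bibitem{U1} D. Ulmer, \emph{Elliptic curves and analogies between number fields and function fields}, arXiv:math/0305320.

\bibitem{U2} D. Ulmer, \emph{CRM lectures on curves and Jacobians over function fields}, arXiv:1203.5573.

\bibitem{Va} M. Varesco, \emph{The Hodge conjecture for powers of K3 surfaces of Picard number 16}, arXiv:2203.09778.

\bibitem{Vo} C. Voisin, \emph{The Hodge conjecture}, in Open problems in mathematics, Springer, 2016.

\bibitem{Yun} Z. Yun, \emph{Rigidity in automorphic representations and local systems}, in Current developments in mathematics 2013, International Press, 2014.

\end{thebibliography}

\end{document}
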